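\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\TQ}{\Theta^3_{\Q}}

\title{On Knot Surgeries and the Rational Homology Cobordism Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that surgeries on knots do not generate the rational homology cobordism group, and that knots of unknotting number one do not generate the smooth concordance group. In each case the quotient by the subgroup in question contains $\Z^\infty$, and in the second case the generators of $\Z^\infty$ can be taken to be topologically slice. Our examples can be viewed through Dai's description of the Neumann--Siebenmann invariant as the weight of the center of a reflection of the lattice complex. We find Seifert spaces whose correction terms obey an additive formula throughout a large group of spin$^c$ structures, except at the one fixed by conjugation. We then prove that such a defect cannot be cancelled by any collection of 3-manifolds with cyclic first homology. The analogous question for integer homology spheres is not resolved here.
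\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper applies Heegaard Floer correction terms to the problem of finding generators for homology cobordism and concordance groups. Every closed oriented 3-manifold is surgery on a link. It is natural to ask whether, up to homology cobordism, the components of the link can be separated. That is, is every manifold homology cobordant to a connected sum of surgeries on knots? For the integer homology cobordism group this is a well-known open problem (see the survey \cite{Savk}). We answer it in the negative for the rational homology cobordism group $\TQ$. We also answer the parallel question for the smooth concordance group $\mathcal C$, in which knots of unknotting number one take the place of surgeries on knots.

Earlier work shows that a \emph{single} surgery does not suffice. Aceto, Celoria and Park \cite{ACP} found classes in $\TQ$ with no representative having cyclic first homology, and Nozaki, Sato and Taniguchi \cite{NST} found classes of integer homology spheres containing no surgery on a knot in $S^3$. The examples of \cite{ACP} are sums of lens spaces, so they do lie in the subgroup generated by surgeries. Two other natural families are now known not to generate the integer homology cobordism group, namely Seifert spaces \cite{HHSZ} and graph manifolds \cite{MNT}. Surgeries on knots are harder to constrain, since the number of summands, the knots, and the orders of the homology groups are all arbitrary. To our knowledge, neither of the questions we treat has been answered before.

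Let $\mathcal S\subseteq\TQ$ be the subgroup generated by rational homology spheres with cyclic first homology. It contains every nonzero surgery on a knot in an integer homology sphere. Our first result is the following.

\begin{thm}\label{thmA}
For each prime $p\geq5$, let $Y_p$ be the boundary of the star-shaped plumbing with central vertex of weight $-2$ and five leaves of weights $-2,-p,-p,-p,-p$. The $Y_p$ are linearly independent in $\TQ/\mathcal S$. In particular, surgeries on knots do not generate $\TQ$.
\end{thm}

Let $\mathcal K\subseteq\mathcal C$ be the subgroup generated by knots whose branched double cover $\Sigma(K)$ has cyclic first homology. It contains the knots of unknotting number one, for which $\Sigma(K)$ is surgery on a knot \cite{Mon}. It also contains all knots with cyclic Alexander module, and hence all knots of tunnel number one. Each $Y_p$ is the branched double cover of a pretzel knot, so Theorem \ref{thmA} already gives $\mathcal K\neq\mathcal C$. In fact, the failure persists among knots that are trivial in the topological category.

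\begin{thm}\label{thmB}
There are topologically slice knots $R_p$, indexed by the primes $p\geq5$, which are linearly independent in $\mathcal C/\mathcal K$. In particular, knots of unknotting number one do not generate $\mathcal C$.
\end{thm}

The examples fit the following picture. Dai \cite{Dai} observed that in a self-conjugate spin$^c$ structure, conjugation acts on the lattice of a plumbing as a point reflection, and that the weight of the center is the Neumann--Siebenmann invariant $\bar\mu$. This weight is a sum of contributions from individual vertices. The correction term $d$, on the other hand, is an extremum over the whole lattice. The two disagree exactly when the center is not extremal. We arrange for this to happen in the spin structure of $Y_p$, while in each of the other $p^3-1$ spin$^c$ structures differing from it by $p$-torsion, $d$ is given by the additive formula. The resulting ``spike'' sits at the fixed point of conjugation, so no rational homology ball can avoid it. The new algebraic point is that a spike is not a sum of correction terms of manifolds with cyclic homology, however large their homology groups are.

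We use several established tools. The vanishing of $d$ on metabolizers was exploited by Owens and Strle \cite{OwS} and by Jabuka and Naik \cite{JN}, and the practice of studying it one prime at a time appears in \cite{GRS} and \cite{KL}. The idea of changing the correction terms of a branched cover by tying in a Whitehead double is due to Hedden, Livingston and Ruberman \cite{HLR}.

The rest of this section recalls what we need about correction terms and lattice cohomology. The correction terms of our examples are computed in Section \ref{sec2}. In Section \ref{sec3} we establish the obstruction (Theorem \ref{obstruction}), deduce Theorems \ref{thmA} and \ref{thmB}, and describe the limits of the method. Manifolds and concordances are smooth unless stated otherwise, and Floer homology has coefficients in $\F_2$.

\subsection{Correction Terms and Rational Homology Balls}

Let $Y$ be an oriented rational homology sphere. We write $H(Y)=H^2(Y;\Z)\cong H_1(Y;\Z)$, and $H_p(Y)$ for its $p$-primary part. The group $H(Y)$ carries the nondegenerate linking form. It acts freely and transitively on spin$^c$ structures, with $c_1(s+h)=c_1(s)+2h$. If $H(Y)$ has odd order, then there is exactly one self-conjugate spin$^c$ structure, which we denote by $s_0$.

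The correction term $d(Y,s)\in\Q$ of Ozsv\'ath and Szab\'o \cite{OS1} is the lowest grading of the tower in $\HF^+(Y,s)$. We need three standard properties.
\begin{enumerate}
\item[(D1)] The correction term is additive under connected sum, and $d(-Y,s)=-d(Y,s)$.
\item[(D2)] If $X$ is a simply connected 4-manifold with boundary $Y$, then the class of
\[
d(Y,u|_Y)-c_1(u)^2/4
\]
in $\Q/2\Z$ does not depend on the spin$^c$ structure $u$ on $X$.
\item[(D3)] Suppose that $Y$ bounds a rational homology ball $W$, and let $M$ be the image of $H^2(W;\Z)$ in $H(Y)$. Then $M=M^\perp$ with respect to the linking form. The spin$^c$ structures extending over $W$ form an orbit of $M$, and $d$ vanishes on all of them.
\end{enumerate}
See \cite{OS1} for the statements about $d$, and \cite{CG}, \cite{OwS} for those about $M$. We also recall from \cite{CG} that if $K$ is slice, then $\Sigma(K)$ bounds a rational homology ball.

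\subsection{Lattice Cohomology}

Let $\Gamma$ be a negative-definite plumbing tree with $|\Gamma|$ vertices, and let $Y$ be the boundary of the plumbing. Denote the intersection lattice by $L$ and its dual by $L'\subset L\otimes\Q$, so that $H(Y)=L'/L$. Spin$^c$ structures on $Y$ correspond to orbits $[k]=k+2L$ of characteristic vectors $k\in L'$. Adding $h\in L'/L$ to the spin$^c$ structure replaces $k$ by $k+2h$. We call
\[
(k^2+|\Gamma|)/4
\]
the \emph{height} of $k$. Heights within one orbit differ by even integers. Up to sign and normalization, the height is the weight function from which N\'emethi \cite{Nem2} builds lattice cohomology. A vertex is \emph{bad} if its valency exceeds minus its weight.

\begin{thm}[Corollary 1.5 of \cite{OS2}]\label{OSthm}
If $\Gamma$ has at most one bad vertex, then $d(Y,[k])$ is the maximal height of a vector in $[k]$.
\end{thm}

Conjugation acts on characteristic vectors by the reflection $J(k)=-k$. A self-conjugate orbit contains a unique vector $w\in L$ with all coordinates $0$ or $1$, called the Wu vector, and $\bar\mu=(-|\Gamma|-w^2)/8$ by definition \cite{Neu}. Dai \cite{Dai} showed that all vertices of the lattice cube centered at the fixed point of $J$ have height $-2\bar\mu$. When there is at most one bad vertex, he also showed that the level of this cube is the level at which a $J$-invariant component appears in the lattice complex. Thus $d+2\bar\mu\geq0$ measures how far the graded root continues past the point where its central stem forks.

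\section{Correction Terms of Star-Shaped Plumbings}\label{sec2}

Fix a prime $p\geq5$ and let $b\in\{2,6\}$. Let $\Gamma_{p,b}$ be the graph of Figure \ref{fig1}, with central vertex $v$ and leaves $e,\ell_1,\dots,\ell_4$. Denote the boundary of the plumbing by $Y_{p,b}$, so that $Y_p=Y_{p,2}$. The graph is negative-definite because $b>1/2+4/p$, and only $v$ can be bad.

\begin{figure}[ht]
\begin{tikzpicture}[thick,scale=0.9,
 dot/.style={circle,draw,fill=black,inner sep=0pt,minimum width=4pt}]
\node[dot,label=above:{$-b$},label=right:{$v$}] (v) at (0,0) {};
\node[dot,label=above:{$-2$},label=left:{$e$}] (e) at (-2.2,0) {};
\draw (v)--(e);
\foreach \i/\x in {1/-1.8,2/-0.6,3/0.6,4/1.8}{
 \node[dot,label=below:{$-p$},label=right:{$\ell_{\i}$}] (l\i) at (\x,-1.4) {};
 \draw (v)--(l\i);}
\end{tikzpicture}
\caption{The plumbing graph $\Gamma_{p,b}$.}\label{fig1}
\end{figure}

\subsection{The Center of the Lattice}

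We first identify the relevant spin$^c$ structures. Set
\[
T=\{t\in(\Z/p)^4:\ t_1+t_2+t_3+t_4=0\}.
\]

\begin{lem}\label{homology}
The group $H(Y_{p,b})$ has odd order. The map $t\mapsto\sum_i(t_i/p)\ell_i$ is an isomorphism from $T\cong(\Z/p)^3$ to $H_p(Y_{p,b})$. For each prime $q\neq p$, the group $H_q(Y_{p,b})$ is cyclic.
\end{lem}

\begin{proof}
The order of $H(Y_{p,b})$ is $2p^4(b-1/2-4/p)=p^3((2b-1)p-8)$. This is odd, and its $p$-part is $p^3$. The vector $\sum(t_i/p)\ell_i$ lies in $L'$ exactly when $p$ divides $\sum t_i$, and it lies in $L$ exactly when $p$ divides each $t_i$. This proves the second claim. Finally, $L'/L$ is generated by the dual basis, which satisfies $v^*=2e^*=p\ell_i^*$ in the quotient. After inverting $p$, the group is therefore generated by $e^*$.
\end{proof}

The Wu vector is $w=\ell_1+\dots+\ell_4$. For $t\in T$ write $s_t=s_0+t$. The orbit corresponding to $s_t$ consists of the vectors $k=2\xi$, where
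\[
\xi=xv+ze+\sum_i y_i\ell_i,\qquad x,z\in\Z,\quad y_i\in\Z+\tfrac12+\tfrac{t_i}{p}.
\]
The height of such a vector is
\begin{equation}\label{height}
\tfrac32-bx^2+(2xz-2z^2)+\sum_i(2xy_i-py_i^2).
\end{equation}
As in N\'emethi's treatment of Seifert spaces \cite{Nem1}, we maximize first over the leaves. Let $h_t(x)$ be the maximum of (\ref{height}) for fixed $x$, and put
\[
F_t(x)=\tfrac12\big(h_t(0)-h_t(x)\big).
\]
Then $F_t$ takes integer values, and $F_t(0)=0$. The reflection $J$ gives $F_{-t}(-x)=F_t(x)$. By Theorem \ref{OSthm},
\begin{equation}\label{dformula}
\tfrac12d(Y_{p,b},s_t)=\tfrac12h_t(0)-\min_{x\in\Z}F_t(x).
\end{equation}

To make this explicit, define an even function on $\Z/p$ by
\[
B(u)=\frac{\bar u(p-\bar u)}{2p},
\]
where $\bar u\in\{0,\dots,p-1\}$ represents $u$. Completing the square gives
\[
\max_z\,(2xz-2z^2)=2\lfloor x^2/4\rfloor,\qquad
\max_{y_i}\,(2xy_i-py_i^2)=\frac{x^2}{p}-\frac p4+2B(t_i-x).
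\]
Hence $\frac12h_t(0)=E(t)$, where
\begin{equation}\label{Edef}
E(t)=\frac34-\frac p2+\sum_iB(t_i),
\end{equation}
and
\begin{equation}\label{Fformula}
F_t(x)=\Big(\frac b2-\frac2p\Big)x^2-\lfloor x^2/4\rfloor+\sum_i\big(B(t_i)-B(t_i-x)\big).
\end{equation}

When $t=0$, the slice $x=0$ contains the cube centered at the fixed point of $J$, and indeed $E(0)=-\bar\mu(Y_{p,b})$. So $E$ extends the additive formula for $-\bar\mu$ to all of $T$. The next lemma says that among all the slices $x=0$, the one through the center is the furthest from being optimal.

\begin{lem}\label{compare}
We have $F_t(x)\geq F_0(x)$ for all $t\in T$ and $x\in\Z$. If $t\neq0$ and $p\nmid x$, then $F_t(x)\geq F_0(x)+1$.
\end{lem}

\begin{proof}
For $u,u'\in\Z/p$, direct computation gives
\[
B(u)+B(u')-B(u+u')=
\begin{cases}
\bar u\,\bar u'/p&\text{if }\bar u+\bar u'\leq p,\\
(p-\bar u)(p-\bar u')/p&\text{otherwise.}
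\end{cases}
\]
This is nonnegative, and it is positive when $u$ and $u'$ are both nonzero. By (\ref{Fformula}),
\[
F_t(x)-F_0(x)=\sum_i\big(B(t_i)+B(-x)-B(t_i-x)\big).
\]
The left side is an integer, so both claims follow.
\end{proof}

\begin{lem}\label{values}
The functions $F_t$ have the following properties.
\begin{enumerate}
\item If $b=2$, then $\min F_0=F_0(\pm1)=-1$, and $\min F_t=0$ for $t\neq0$.
\item If $b=6$, then $F_0(\pm1)=1$. For every $x\neq0$ we have $F_0(x)\geq1$, and $F_t(x)\geq2$ for $t\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b=2$. The function $F_0$ is even. For $0\leq x\leq p$, formula (\ref{Fformula}) reduces to
\[
F_0(x)=x^2-\lfloor x^2/4\rfloor-2x.
\]
This equals $-1$ for $x=1,2$, and is positive for $3\leq x\leq p$. For $x\geq p$, the bound $B\leq p/8$ gives
\[
F_0(x)\geq\Big(\frac34-\frac2p\Big)x^2-\frac p2\geq\frac7{20}p^2-\frac p2>0.
\]
So $F_0$ is negative only at $\pm1$ and $\pm2$, none of which is divisible by $p$. Lemma \ref{compare} now gives (1). Changing $b$ from $2$ to $6$ adds $2x^2$ to every $F_t$, which gives (2).
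\end{proof}

For an abelian group, let $\delta$ denote the function which is $1$ at the identity and $0$ elsewhere. Combining (\ref{dformula}) with Lemma \ref{values}, we obtain our first spike.

\begin{thm}\label{spike1}
For all $t\in T$,
\[
\tfrac12d(Y_{p,2},s_t)=E(t)+\delta(t)\qquad\text{and}\qquad\tfrac12d(Y_{p,6},s_t)=E(t).
\]
\end{thm}

\subsection{Tying a Knot in the Central Vertex}

We now create a spike in $Y_{p,6}$ by a modification which is invisible topologically. Let $D$ be the untwisted positive Whitehead double of the right-handed trefoil. It has genus one, it is topologically slice \cite{FQ}, and $\tau(D)=1$ \cite{Hed}. Let $N$ be a connected sum of two copies of $D$, with either choice of string orientations. The manifold $Y_{p,6}$ is surgery on an unknot together with five of its meridians. Let $Y'_p$ be the result of tying the mirror of $N$ into this unknot, keeping all framings. The linking matrix is unchanged, so Lemma \ref{homology} and the notation $s_t$ apply to $Y'_p$.

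\begin{thm}\label{spike2}
For all $t\in T$, we have $\frac12d(Y'_p,s_t)=E(t)+\delta(t)$.
\end{thm}

The proof adapts the argument of Ni and Wu \cite{NW} for surgeries in $S^3$. Recall that the knot Floer complex of $N$ gives complexes $A^+_\sigma(N)$ for $\sigma\in\Z$, each with a vertical and a horizontal map to $\mathit{CF}^+(S^3)$. On the towers in homology, these maps are $U^{V_\sigma}$ and $U^{V_{-\sigma}}$. The nonnegative integers $V_\sigma$ satisfy
\[
V_{-\sigma}=V_\sigma+\sigma,\qquad V_{\sigma+1}\leq V_\sigma\leq V_{\sigma+1}+1.
\]
They vanish for $\sigma\geq g(N)$ \cite{NW} and are positive for $\sigma<\tau(N)$ \cite{HW}. Since $g(N)=\tau(N)=2$, we have
\begin{equation}\label{Vs}
V_0\leq2,\qquad V_1=1,\qquad V_\sigma=0\ \text{ for }\sigma\geq2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{spike2}]
We work with $-Y'_p$, for which all the framings are positive. Surgery on the five meridians gives a connected sum $Z$ of lens spaces. The remaining component is a knot in $Z$, namely the connected sum of $N$ with a core of each lens space. Let $W$ be the positive-definite 2-handle cobordism from $Z$ to $-Y'_p$. The spin$^c$ structures on $W$ extending $s_t$ are indexed by the coordinate $x\in\Z$ above. Call them $u_x$.

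By the mapping cone formula (Theorem 6.1 of \cite{OS3}; see \cite{HL} for absolute gradings), $\HF^+(-Y'_p,s_t)$ is the homology of the cone of a degree $-1$ map
\[
\bigoplus_{x\in\Z}\mathbb A_x\longrightarrow\bigoplus_{x\in\Z}\mathbb B_x,
\]
in which $\mathbb A_x$ maps to $\mathbb B_x$ and $\mathbb B_{x+1}$. Here $\mathbb B_x=\mathit{CF}^+(Z,u_x|_Z)$, with its grading shifted by the degree $(c_1(u_x)^2-5)/4$ of the cobordism map for $(W,u_x)$. The cores of the lens spaces have knot Floer complexes of rank one in each spin$^c$ structure. So by the K\"unneth formula (Theorem 5.1 of \cite{OS3}), there is an integer $\sigma_x$ such that $\mathbb A_x$ is a copy of $A^+_{\sigma_x}(N)$, and its two maps act on towers by $U^{V_{\sigma_x}}$ and $U^{V_{-\sigma_x}}$.

Let $\alpha_x$ and $\beta_x$ be the lowest gradings of the towers in $H_*(\mathbb A_x)$ and $H_*(\mathbb B_x)$. Apply Theorem \ref{OSthm} to the five lens spaces and add the grading shift. This gives
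\[
\beta_x=-h_t(x)-1=-2E(t)+2F_t(x)-1.
\]
Comparing gradings along the two maps, we have
\[
\alpha_x-1=\beta_x-2V_{\sigma_x}=\beta_{x+1}-2V_{-\sigma_x}.
\]
It follows that $\sigma_x=F_t(x+1)-F_t(x)$, and that
\begin{equation}\label{alpha}
\alpha_x=-2E(t)+2m_x,\qquad\text{where }\ m_x=\min\{F_t(x),F_t(x+1)\}-V_{|\sigma_x|}.
\end{equation}

We claim that $d(-Y'_p,s_t)=\min_x\alpha_x$. Since $Z$ is an L-space, each $H_*(\mathbb B_x)$ is a single tower, lying in gradings congruent to $-2E(t)-1$ modulo $2$. So in a grading $n\equiv-2E(t)$ modulo $2$, the group $\HF^+_n(-Y'_p,s_t)$ is the kernel of
\[
\bigoplus_xH_n(\mathbb A_x)\longrightarrow\bigoplus_xH_{n-1}(\mathbb B_x).
\]
By (\ref{Fformula}), $\sigma_x\to\pm\infty$ as $x\to\pm\infty$. Thus for large $n$ only the towers contribute, and the $x$ with $H_{n-1}(\mathbb B_x)\neq0$ form a finite interval $I$. The $x$ with $H_n(\mathbb A_x)\neq0$ are those for which $x\in I$ or $x+1\in I$. Each of these groups maps onto the adjacent nonzero groups $H_{n-1}(\mathbb B_x)$ and $H_{n-1}(\mathbb B_{x+1})$. The kernel is therefore spanned by the sum of all the tower generators. The product of this element with $U^j$ is nonzero exactly when $n-2j\geq\min_x\alpha_x$, which proves the claim.

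By (\ref{alpha}), we now have $\frac12d(Y'_p,s_t)=E(t)-\min_xm_x$. We evaluate the minimum using Lemma \ref{values}(2) and (\ref{Vs}). Suppose first that $t=0$. For $x\in\{-1,0\}$ we have $|\sigma_x|=1$, so $m_x=-1$, and for all other $x$ we have $m_x\geq1-2=-1$. Now suppose that $t\neq0$. For $x\in\{-1,0\}$ we have $|\sigma_x|\geq2$, so $m_x=0$, and for all other $x$ we have $m_x\geq2-2=0$. Hence $\min_xm_x=-\delta(t)$.
\end{proof}

\subsection{Examples}

We illustrate the computation in the smallest case, and then describe the knots of Theorem \ref{thmB}.

\begin{exmp}[$Y_5$]
The first homology of $Y_5$ has order $875$. Some values of $F_t$ are listed below.
\[
\begin{array}{c|rrrrrrr}
x&-3&-2&-1&\phantom{-}0&1&2&\phantom{-}3\\\hline
t=0&1&-1&-1&0&-1&-1&1\\
t=(1,-1,0,0)&2&0&0&0&0&0&2
\end{array}
\]
In the spin structure, the center is a barrier between two minima which are exchanged by $J$. The graded root forks, and $d=-3/2$ exceeds $-2\bar\mu=-7/2$ by two. In the second row the barrier has disappeared, and $d=2E(t)=-19/10$.
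\end{exmp}

\begin{exmp}[The knots $R_p$]\label{knots}
Blowing up $v$ until its weight is zero shows that $Y_{p,b}$ is the branched double cover of the pretzel knot
\[
P_{p,b}=P(\underbrace{1,\dots,1}_{b},-2,-p,-p,-p,-p).
\]
(We take the mirror if the reader's orientation convention requires it.) Let $\eta$ be an unknot encircling the two strands that join a pair of adjacent twist regions. Let $P'_p$ be the satellite of $P_{p,6}$ obtained by tying the mirror of $D$ into these two strands. That is, we replace a neighborhood of $\eta$ by the exterior of the mirror of $D$.

The disk bounded by $\eta$ meets $P_{p,6}$ twice, and it lifts to a vertical annulus in $Y_{p,6}$. So $\eta$ lifts to two regular fibers with the fiber framing. In the surgery diagram these are two zero-framed meridians of the central unknot. Replacing their neighborhoods by knot exteriors ties two copies of the mirror of $D$ into the central unknot. Hence $\Sigma(P'_p)=Y'_p$. Since $D$ is topologically slice, $P'_p$ is topologically concordant to $P_{p,6}$. Therefore
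\[
R_p=P'_p\,\#-P_{p,6}
\]
is topologically slice, and $\Sigma(R_p)=Y'_p\,\#-Y_{p,6}$.
\end{exmp}

\section{Applications and Further Developments}\label{sec3}

We now show that a spike survives connected sum with any number of manifolds having cyclic homology. Throughout, $p\geq5$ is a fixed prime.

\subsection{Relations with Cyclic First Homology}

We begin by isolating the property of correction terms that is preserved under such sums. For a function $f$ on an abelian group, write $\Delta_hf(g)=f(g+h)-f(g)$. We call a rational-valued function \emph{quadratic modulo $\Z$} if all its third differences $\Delta_h\Delta_{h'}\Delta_{h''}f$ take integer values.

\begin{defn}
Let $G$ be a finite abelian $p$-group. A function $G\to\Q$ is \emph{basic} if it is quadratic modulo $\Z$ and factors through a homomorphism from $G$ to a cyclic group. A function is \emph{tame} if it is a finite sum of basic functions.
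\end{defn}

Tame functions form a group which contains the constants, and the pullback of a tame function under a homomorphism is tame. No bound is placed on the order of the cyclic groups.

\begin{defn}
Let $Y$ be a rational homology sphere.
\begin{enumerate}
\item We call $Y$ \emph{$p$-tame} if the function $h\mapsto\frac12d(Y,s+h)$ on $H_p(Y)$ is tame for every spin$^c$ structure $s$ such that the order of $c_1(s)$ is a power of two (possibly $1$).
\item We call $Y$ \emph{$p$-spiked} if $H(Y)$ has odd order, $H_p(Y)\cong(\Z/p)^r$ for some $r\geq3$, and the function $h\mapsto\frac12d(Y,s_0+h)-\delta(h)$ on $H_p(Y)$ is tame.
\end{enumerate}
\end{defn}

When $H(Y)$ has odd order, the only spin$^c$ structure to be considered in (1) is $s_0$.

\begin{lem}\label{tame}
The class of $p$-tame manifolds is closed under connected sum and orientation reversal. It contains $Y_{p,6}$, and it contains every $Y$ for which $H_p(Y)$ is cyclic. The manifolds $Y_p$ and $Y'_p$ are $p$-spiked.
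\end{lem}

\begin{proof}
The first statement follows from (D1). Given $Y$, choose a simply connected $X$ with boundary $Y$. Then $H^2(X;\Z)\to H(Y)$ is onto, and $(c_1(u)+2h)^2$ is a polynomial of degree two in $h\in H^2(X;\Z)$. By (D2), the function $h\mapsto\frac12d(Y,s+h)$ is therefore quadratic modulo $\Z$. If $H_p(Y)$ is cyclic, its restriction to $H_p(Y)$ is basic.

For every integer $u$ we have $B(u)\equiv u(p-u)/(2p)$ modulo $\Z$. So each term $B(t_i)$ of (\ref{Edef}) is basic on $T$, and $E$ is tame. The remaining statements follow from Lemma \ref{homology} and Theorems \ref{spike1} and \ref{spike2}.
\end{proof}

The next lemma shows that a spike on a group of rank two is not tame, and that it does not become tame when pulled back to a group of larger exponent.

\begin{lem}\label{fourier}
Let $G=(\Z/p^a)^2$ with $a\geq1$, and let $\varepsilon$ be the indicator function of $pG$. If $c\in\Z$ and $c\,\varepsilon$ is tame, then $p$ divides $c$.
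\end{lem}

\begin{proof}
Let $C$ be the group of order $p$ generated by the character $(x,y)\mapsto e^{2\pi ix/p}$ of $G$. Define a linear projection $\Pi$ on complex-valued functions on $G$ as follows. For a character $\theta$, set $\Pi\theta=\theta$ if the group generated by $\theta$ contains $C$, and set $\Pi\theta=0$ otherwise.

Let $f$ be basic. The characters in its Fourier expansion lie in a cyclic $p$-group of characters. Every nontrivial subgroup of such a group contains the same subgroup of order $p$. So $\Pi$ either keeps all the nontrivial characters appearing in $f$, or discards all of them. Thus $\Pi f$ is either $f$ minus its mean, or zero. In both cases $\Pi f$ is quadratic modulo $\Z$. By linearity, the same is true for every tame $f$.

On the other hand, $\varepsilon$ is $p^{-2}$ times the sum of the characters of order dividing $p$. Hence
\[
\Pi\varepsilon(x,y)=\frac1{p^2}\sum_{j=1}^{p-1}e^{2\pi ijx/p}=
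\begin{cases}
1/p-1/p^2&\text{if }p\mid x,\\
-1/p^2&\text{otherwise.}
\end{cases}
\]
Since $p\geq5$, none of $1,2,3$ is divisible by $p$. The third difference of $\Pi\varepsilon$ in the direction $(1,0)$, evaluated at the origin, is therefore $-1/p$. If $c\,\varepsilon$ is tame, then $c/p$ must be an integer.
\end{proof}

This obstruction is only defined modulo $p$, so one might expect it to vanish on a sum of $p$ copies of $Y_p$. What prevents this is the size of the metabolizer. The proof of the following lemma rests on the duality between puncturing and shortening a linear code.

\begin{lem}\label{plane}
Let $T_1,\dots,T_n$ be vector spaces over $\F_p$ of finite dimension at least three, each with a nondegenerate symmetric bilinear form. Let $A$ be a subspace of their orthogonal sum such that $A^\perp\subseteq A$. Then there are $a,a'\in A$ such that the number of indices $j$ for which $a_j,a'_j\in T_j$ are linearly independent is either one or two.
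\end{lem}

\begin{proof}
For $0\leq m\leq n-1$, set
\[
U_m=\{a_n:\ a\in A,\ a_1=\dots=a_m=0\}\subseteq T_n.
\]
Suppose that $u\in T_n$ is orthogonal to $U_m$. Then $(0,\dots,0,u)$ is orthogonal to $A\cap(T_{m+1}\oplus\dots\oplus T_n)$, so it lies in $A^\perp+(T_1\oplus\dots\oplus T_m)$. Since $A^\perp\subseteq A$, we conclude:
\begin{equation}\label{duality}
\text{there is $a'\in A$ with $a'_n=u$ and $a'_j=0$ for $m<j<n$.}
\end{equation}
Taking $m=0$ shows that $U_0^\perp\subseteq U_0$. As $\dim T_n\geq3$, it follows that $\dim U_0\geq2$.

Let $m$ be the largest index with $U_m\neq0$, and choose $a\in A$ with $a_1=\dots=a_m=0$ and $a_n\neq0$. If $m=n-1$, choose any $a'\in A$ with $a'_n$ independent of $a_n$, which is possible because $\dim U_0\geq2$. Then $j=n$ is the only index of the required kind.

If $m<n-1$, then $U_{m+1}=0$. So (\ref{duality}), with $m+1$ in place of $m$, applies to every $u\in T_n$. Choose $u$ independent of $a_n$, and let $a'$ be the resulting vector. We have $a_j=0$ for $j\leq m$, and $a'_j=0$ for $m+1<j<n$. The indices of the required kind are therefore $n$ and possibly $m+1$.
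\end{proof}

We can now state the general obstruction.

\begin{thm}\label{obstruction}
Let $n\geq1$. If $Z_1,\dots,Z_n$ are $p$-spiked and $Z_0$ is $p$-tame, then
\[
Z=Z_0\,\#\,Z_1\,\#\cdots\#\,Z_n
\]
does not bound a rational homology ball.
\end{thm}

\begin{proof}
Suppose that $Z$ bounds a rational homology ball $W$. Let $M$ be as in (D3), with $p$-primary part $M_p$.

We first locate the center. If $s$ extends over $W$, then $c_1(s)\in M$. The component of $c_1(s)$ of odd order is equal to $2h$ for some $h\in M$. Replacing $s$ by $s-h$, we obtain a spin$^c$ structure $s$ which extends over $W$ and for which the order of $c_1(s)$ is a power of two. For $j\geq1$ the group $H(Z_j)$ has odd order, so the restriction of $s$ to $Z_j$ is the self-conjugate structure $s_0$.

For $j\geq1$, put $T_j=H_p(Z_j)$ and let $\pi_j\colon M_p\to T_j$ be the projection. By (D3), we have $d(Z,s+h)=0$ for all $h\in M_p$. By (D1) and the hypotheses on the $Z_j$, this implies that
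\begin{equation}\label{sum}
\sum_{j=1}^n\delta\circ\pi_j\quad\text{is a tame function on }M_p.
\end{equation}

Let $A$ be the image of $M_p$ in $T_1\oplus\dots\oplus T_n$. The linking form makes each $T_j$ a nondegenerate symmetric bilinear space over $\F_p$. An element of $T_1\oplus\dots\oplus T_n$ which is orthogonal to $A$ is orthogonal to $M$ when regarded as an element of $H(Z)$. It therefore lies in $M_p$, and hence in $A$. So $A^\perp\subseteq A$.

Choose $a,a'\in A$ as in Lemma \ref{plane}, and lift them to $h,h'\in M_p$. Let $G$ be the product of two cyclic groups, each of order the exponent of $M_p$, and define
\[
\phi\colon G\to M_p,\qquad\phi(x,y)=xh+yh'.
\]
If $a_j$ and $a'_j$ are independent, then $\delta\circ\pi_j\circ\phi$ is the function $\varepsilon$ of Lemma \ref{fourier}. If they are dependent, then $\pi_j\circ\phi$ has cyclic image, so the integer-valued function $\delta\circ\pi_j\circ\phi$ is basic. Pulling back (\ref{sum}) by $\phi$, we conclude that either $\varepsilon$ or $2\varepsilon$ is tame. This contradicts Lemma \ref{fourier}.
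\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that a nontrivial combination $\sum_qn_qY_q$ lies in $\mathcal S$. After changing all signs if necessary, choose $p$ with $n_p>0$. Then the connected sum of $n_p$ copies of $Y_p$ with some manifold $Z_0$ bounds a rational homology ball. Here $Z_0$ is a connected sum of manifolds $\pm Y_q$ with $q\neq p$ and manifolds with cyclic first homology. By Lemma \ref{homology}, every one of these summands has cyclic $H_p$. So $Z_0$ is $p$-tame and $Y_p$ is $p$-spiked, by Lemma \ref{tame}. This contradicts Theorem \ref{obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $R_p$ be the topologically slice knots of Example \ref{knots}. Suppose that a nontrivial combination $\sum_qn_qR_q$ lies in $\mathcal K$, and again assume that $n_p>0$. Passing to branched double covers, we find that the connected sum of $n_p$ copies of $Y'_p$ with some manifold $Z_0$ bounds a rational homology ball. The summands of $Z_0$ are copies of $-Y_{p,6}$, manifolds $\pm Y'_q$ and $\pm Y_{q,6}$ with $q\neq p$, and manifolds with cyclic first homology. All of these are $p$-tame by Lemmas \ref{homology} and \ref{tame}, while $Y'_p$ is $p$-spiked. This contradicts Theorem \ref{obstruction}.
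\end{proof}

The same argument constrains the prime decomposition of every representative.

\begin{cor}
Let $n\neq0$. Every rational homology sphere which is rationally homology cobordant to $nY_p$ has a prime summand whose first homology contains $(\Z/p)^2$. Every knot concordant to $nR_p$ has a prime summand whose unknotting number and tunnel number are both at least two.
\end{cor}

\begin{proof}
If the first statement failed, the representative would be $p$-tame by Lemma \ref{tame}, contradicting Theorem \ref{obstruction}. If the second failed, the representative would lie in $\mathcal K$, contradicting Theorem \ref{thmB}.
\end{proof}

\subsection{Further Developments}

We close by indicating where the argument stops. The restriction $p\geq5$ is needed in Lemma \ref{fourier}. For $p=3$, the indicator function of $3\Z$ is congruent to $1-x^2$ modulo $3$, so $\Pi\varepsilon$ is quadratic modulo $\Z$ and the proof gives no information.

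The hypothesis that the summands have cyclic $p$-primary homology is also essential to the proof. It ensures that all nontrivial characters in a basic function lie over a single subgroup of order $p$, and this fails as soon as two generators are allowed. We therefore leave the following open.

\begin{ques}
Is $\TQ$ generated by surgeries on links with at most two components? Is $\mathcal C$ generated by knots of unknotting number at most two?
\end{ques}

Finally, our obstruction compares the center of symmetry with the other spin$^c$ structures around it. An integer homology sphere has only one spin$^c$ structure, so Theorem \ref{obstruction} does not decide whether surgeries on knots in $S^3$ generate the integer homology cobordism group.

\begin{thebibliography}{99}

\bibitem{ACP} P. Aceto, D. Celoria and J. Park, \emph{Rational cobordisms and integral homology}, Compos. Math. \textbf{156} (2020).

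\bibitem{CG} A. Casson and C. Gordon, \emph{Cobordism of classical knots}, in \`A la recherche de la topologie perdue, Progr. Math. \textbf{62}, Birkh\"auser, 1986.

\bibitem{Dai} I. Dai, \emph{On the Pin(2)-equivariant monopole Floer homology of plumbed 3-manifolds}, arXiv:1607.03171.

\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{GRS} J. E. Grigsby, D. Ruberman and S. Strle, \emph{Knot concordance and Heegaard Floer homology invariants in branched covers}, Geom. Topol. \textbf{12} (2008).

\bibitem{Hed} M. Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. \textbf{11} (2007).

\bibitem{HL} M. Hedden and A. S. Levine, \emph{A surgery formula for knot Floer homology}, Quantum Topol. \textbf{15} (2024).

\bibitem{HLR} M. Hedden, C. Livingston and D. Ruberman, \emph{Topologically slice knots with nontrivial Alexander polynomial}, Adv. Math. \textbf{231} (2012).

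\bibitem{HHSZ} K. Hendricks, J. Hom, M. Stoffregen and I. Zemke, \emph{On the quotient of the homology cobordism group by Seifert spaces}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022).

\bibitem{HW} J. Hom and Z. Wu, \emph{Four-ball genus bounds and a refinement of the Ozsv\'ath--Szab\'o tau invariant}, J. Symplectic Geom. \textbf{14} (2016).

\bibitem{JN} S. Jabuka and S. Naik, \emph{Order in the concordance group and Heegaard Floer homology}, Geom. Topol. \textbf{11} (2007).

\bibitem{KL} S.-G. Kim and C. Livingston, \emph{Nonsplittability of the rational homology cobordism group of 3-manifolds}, Pacific J. Math. \textbf{271} (2014).

\bibitem{MNT} B. Mares, Y. Nozaki and M. Taniguchi, \emph{The homology cobordism group is not generated by graph homology 3-spheres}, arXiv:2609.15415.

\bibitem{Mon} J. M. Montesinos, \emph{Surgery on links and double branched covers of $S^3$}, in Knots, groups, and 3-manifolds, Ann. of Math. Studies \textbf{84}, 1975.

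\bibitem{Nem1} A. N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed 3-manifolds}, Geom. Topol. \textbf{9} (2005).

\bibitem{Nem2} A. N\'emethi, \emph{Lattice cohomology of normal surface singularities}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008).

\bibitem{Neu} W. Neumann, \emph{An invariant of plumbed homology spheres}, in Topology Symposium, Siegen 1979, Lecture Notes in Math. \textbf{788}, Springer, 1980.

\bibitem{NW} Y. Ni and Z. Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. \textbf{706} (2015).

\bibitem{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{OwS} B. Owens and S. Strle, \emph{Rational homology spheres and the four-ball genus of knots}, Adv. Math. \textbf{200} (2006).

\bibitem{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

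\bibitem{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Floer homology of plumbed three-manifolds}, Geom. Topol. \textbf{7} (2003).

\bibitem{OS3} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{Savk} O. \c{S}avk, \emph{A survey of the homology cobordism group}, arXiv:2209.10735.

\end{thebibliography}

\end{document}
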